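\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\HF}{\widehat{\mathrm{HF}}}
\newcommand{\Sig}{\Sigma}
\newcommand{\la}{\lambda}
\newcommand{\g}{\mathfrak g}

\begin{document}

\title{The L-space conjecture holds for random three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y_n$ be the three-manifold obtained by gluing two handlebodies of genus $g\geq 2$ by a random word of length $n$ in the mapping class group. We show that, outside an event of exponentially small probability, $Y_n$ admits a co-orientable taut foliation, its fundamental group is left-orderable, and the ratio $\dim\HF(Y_n)/|H_1(Y_n;\Z)|$ is exponentially large in $n$. In particular, the three conditions in the L-space conjecture are all satisfied by a random three-manifold. The foliation comes from a sutured manifold construction which gives a uniform Dehn filling criterion in terms of the Thurston norm. We also show that the rank of the Heegaard Floer homology of a random integral homology sphere tends to infinity in probability.
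\end{abstract}
\maketitle

\section{Introduction}
\subsection{Introduction and the main results}
For three-manifolds with boundary, the relation between Heegaard Floer theory and taut foliations is well understood. Gabai showed that taut sutured manifolds carry taut foliations \cite{Ga}, and Juh\'asz showed that sutured Floer homology detects tautness \cite{Ju1}. Alishahi and Eftekhary extended this detection result, together with the surgery exact triangles, to their refinement of the sutured complex \cite{AE}. A rational homology sphere has no non-separating surface with which to begin a hierarchy, and the corresponding statement is one of the central problems of the subject.

We work over $\F=\Z/2\Z$. For a rational homology sphere $Y$ set
$$\varrho(Y):=\frac{\dim\HF(Y)}{|H_1(Y;\Z)|}\geq 1.$$
Then $Y$ is an \emph{L-space} if $\varrho(Y)=1$. The \emph{L-space conjecture} of Boyer, Gordon and Watson \cite{BGW} and Juh\'asz \cite{Ju2} predicts that three conditions on an irreducible rational homology sphere $Y$ are equivalent: $Y$ admits a co-orientable taut foliation; $\pi_1(Y)$ is left-orderable; $Y$ is not an L-space. As usual in this context, foliations are only required to be $C^0$, and taut means that every leaf meets a closed transversal.

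In this paper we prove the conjecture for random three-manifolds in the sense of Dunfield and Thurston \cite{DT}, and determine on which side of the dichotomy they lie. Let $S^3=H\cup_\Sig H'$ be the Heegaard splitting of genus $g\geq 2$. Let $\mu$ be a symmetric probability measure with finite support on the mapping class group of $\Sig$, and let $s_1,s_2,\dots$ be independent with law $\mu$. We write $Y_n$ for the manifold obtained by regluing the two handlebodies by $s_1\cdots s_n$. Our main result is the following.

\begin{thm}\label{thm:main}
Suppose that the support of $\mu$ generates the mapping class group. There are $c,C>0$ such that, with probability at least $1-Ce^{-cn}$, the manifold $Y_n$ is an irreducible rational homology sphere and
\begin{enumerate}
\item $Y_n$ admits a co-orientable taut foliation,
\item $\dim\HF(Y_n)\geq e^{cn}\,|H_1(Y_n;\Z)|$, and
\item $\pi_1(Y_n)$ has a non-abelian representation in $\widetilde{\mathrm{SL}}_2(\R)$ and is left-orderable.
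\end{enumerate}
\end{thm}

By the Borel--Cantelli lemma, almost surely all but finitely many of the $Y_n$ satisfy the L-space conjecture. Part (2) has the correct order of growth, since $Y_n$ has a Heegaard diagram with at most exponentially many generators.

Part (1) rests on a statement which involves no probability. We denote the Thurston norm on $H^1(M;\Q)$ by $x$.

\begin{thm}\label{thm:pants}
For every $B$ there is an $N_0$ with the following property. Let $M$ be a compact connected oriented three-manifold bounded by three tori $T_1,T_2,T_3$. Let $F\subset M$ be a properly embedded oriented pair of pants with boundary curves $\sigma_i\subset T_i$, and let $\eta_i\subset T_i$ be a curve meeting $F$ once positively. Suppose that $\xi\in H^1(M;\Q)$ satisfies
$$(e_1,e_2,e_3):=\big(\xi(\sigma_1),\xi(\sigma_2),\xi(\sigma_3)\big)=\pm(1,1,-2),\qquad x(\xi)\leq B,\qquad |\xi(\eta_i)|\leq B.$$
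For an integer $N\geq N_0$ let $Y$ be the Dehn filling of $M$ along the slopes $\eta_i-(2N/e_i)\sigma_i$. If $Y$ is an irreducible rational homology sphere, then it admits a co-orientable taut foliation.
\end{thm}

The point is that $N_0$ does not depend on $M$. A random word of length $n$ only contains Dehn twists of order about $\log n$, while the rest of the manifold has complexity about $n$. A statement about all sufficiently long fillings of each individual $M$ would thus be of no use.

Ozsv\'ath and Szab\'o conjectured that $S^3$ and the Poincar\'e sphere are the only irreducible integral homology spheres which are L-spaces. A different argument, based on a surgery exact triangle, verifies this for random homology spheres.

\begin{thm}\label{thm:torelli}
Suppose that $g\geq3$ and that the support of $\mu$ generates the Torelli group. For every $R$, the probability that $\dim\HF(Y_n)\leq R$ tends to zero as $n\to\infty$.
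\end{thm}

We do not construct foliations or orders in the setting of theorem~\ref{thm:torelli}. Our constructions use the expansion of $H^1(\Sig;\R)$ by the random word, which is absent there.

\subsection{Previous results and the history}
A manifold with a co-orientable taut foliation is not an L-space, by the work of Ozsv\'ath and Szab\'o \cite{OS2}, Bowden \cite{Bo}, and Kazez and Roberts \cite{KaR}. The whole conjecture is known for graph manifolds \cite{BC,HRRW}. In Heegaard genus two, Li showed that a left order produces a taut foliation \cite{Li}. For hyperbolic manifolds there is evidence from many families of surgeries and branched covers, and from Dunfield's study of about 300,000 examples, nearly half of which are L-spaces \cite{Du}.

Random Heegaard splittings were introduced in \cite{DT}, where it is shown that they give rational homology spheres with probability tending to one. Maher proved that they are hyperbolic \cite{Ma}. Lubotzky, Maher and Wu made this estimate exponential and studied the Casson invariant of random homology spheres \cite{LMW}. We are not aware of earlier work deciding any of the three conditions of the L-space conjecture in these models.

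The closest predecessors of theorem~\ref{thm:pants} are the theorems of Roberts \cite{Ro} and Kalelkar and Roberts \cite{KR} on fillings of fibered manifolds, and that of Li and Roberts \cite{LR} on fillings of knot complements. They give taut foliations for slopes close to the boundary slope of a norm-minimizing surface. Outside the fibered case with connected boundary, the size of the neighborhood there depends on the manifold. Our proof combines Gabai's theorem with the classical device of absorbing holonomy into a commutator.

Part (2) of theorem~\ref{thm:main} is an iteration of the large surgery formula of Ozsv\'ath and Szab\'o \cite{OS3}. Representations in $\widetilde{\mathrm{SL}}_2(\R)$ are a standard source of left orders (see \cite{BRW,CD}). We produce them by the Lyapunov--Perron method for non-uniform unstable manifolds (compare \cite{Ru}), applied at the trivial representation. The use of a twisted exact triangle to get linear growth under Dehn twisting, as in theorem~\ref{thm:torelli}, appears in the work of Hedden and Mark \cite{HM}.

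\subsection{Outline of the paper}
Section~\ref{sec:background} fixes the notation and collects the background. In section~\ref{sec:prob} we show that any fixed word $W$ occurs in a random word at linearly many \emph{regular} places. At such a place, a cohomology class which extends over one of the two handlebodies decays exponentially as it is carried towards that handlebody.

We then take $W$ to be a product of powers of Dehn twists. In section~\ref{sec:norm} we deduce that the complement of the twisting curves carries classes of bounded Thurston norm, with a bound independent of both $n$ and the powers. This gives the foliation in section~\ref{sec:foliation} and the growth of Floer homology in section~\ref{sec:floer}. In section~\ref{sec:orders} a non-linear form of the same decay gives the representation. Section~\ref{sec:torelli} treats homology spheres.

\section{Background on Heegaard splittings and sutured manifolds}\label{sec:background}
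\subsection{Handlebodies and Lagrangians}
All handlebodies come with an identification of their boundary with $\Sig$, so that the mapping class group acts on them. Two handlebodies determine a closed manifold $Y(H_1,H_2)\cong Y(fH_1,fH_2)$, and $Y_n=Y(H,s_1\cdots s_nH')$. A cut system $\alpha=\{\alpha_1,\dots,\alpha_g\}$ determines a handlebody $H_\alpha$. We write $T_c$ for the Dehn twist about a curve $c$ and set $T_\alpha=\prod_iT_{\alpha_i}$.

Give $V=H^1(\Sig;\R)$ a Euclidean norm for which some symplectic basis is orthonormal. The classes which extend over a handlebody $H_1$ form a Lagrangian $\Lambda_{H_1}\subset V$, and $\Lambda_{fH_1}=f\Lambda_{H_1}$. For $v\in V$ put $v(\alpha)=(v(\alpha_1),\dots,v(\alpha_g))\in\R^g$, so that $\Lambda_{H_\alpha}=\{v\mid v(\alpha)=0\}$.

\begin{thm}[\cite{LMW}]\label{thm:distance}
In the setting of theorem~\ref{thm:main} or theorem~\ref{thm:torelli}, the probability that the splitting $(H,s_1\cdots s_nH')$ has Hempel distance less than $2$ decays exponentially in $n$.
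\end{thm}

By Haken's lemma, $Y_n$ is irreducible outside this event.

\subsection{The Thurston norm and sutured manifolds}
The Thurston norm is the maximum of finitely many linear functions which are integral on $H^1(M;\Z)$ \cite{Th}. If a class extends over a Dehn filling, its norm does not increase, since a dual surface may be capped off by disks and annuli. We use two facts from \cite[\S\S3--5]{Ga}.
\begin{itemize}
\item[(G1)] Let $M$ be irreducible with toral boundary. Decomposing $M$ along an incompressible norm-minimizing surface, whose boundary is essential and coherently oriented on each torus, gives a taut sutured manifold. Decomposing along product disks preserves tautness.
\item[(G2)] A taut sutured manifold in which every component has an annular suture carries a co-oriented foliation which is tangent to $R_\pm$ and transverse to the sutures, with no Reeb annuli on the sutures. Every interior leaf meets a closed transversal or a transverse arc with ends on $R_+\cup R_-$.
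\end{itemize}

\subsection{A splitting of the Brieskorn sphere $\Sigma(2,3,7)$}
Let $G=\widetilde{\mathrm{SL}}_2(\R)$, with Lie algebra $\g$. Call an element of $G$ a \emph{regular exponential} if it equals $\exp X$ for some $X$ at which $\exp$ is a local diffeomorphism. The identity is one, as is every element which projects to a non-trivial elliptic element of $\mathrm{PSL}_2(\R)$. Let $P=\Sigma(2,3,7)$, with either orientation. It is an integral homology sphere with $\dim\HF(P)=3$.

\begin{lem}\label{lem:model}
There are cut systems $\alpha,\beta$ with $Y(H_\alpha,H_\beta)=P$, and a non-abelian representation $\rho_0:\pi_1(P)\to G$ with $H^0(\pi_1P;\g)=H^1(\pi_1P;\g)=0$, for which the following holds. There are standard generators $a_1,b_1,\dots,a_g,b_g$ of $\pi_1(\Sig)$ such that $a_i$ is freely homotopic to $\alpha_i$ and every $\rho_0(b_i)$ is a regular exponential. There is also such a system of generators for $\beta$.
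\end{lem}
\begin{proof}
The quotient of $\pi_1(P)$ by its center is the $(2,3,7)$ triangle group $\Delta\subset\mathrm{PSL}_2(\R)$. Since $H^2(P;\Z)=0$, the quotient map lifts to $\rho_0:\pi_1(P)\to G$. We have $\g^\Delta=0$, and $H^1(\Delta;\g)=0$ by the rigidity of triangle groups \cite{We}. The inflation-restriction sequence gives $H^1(\pi_1P;\g)=0$.

Write $P$ as a union of three fibered solid tori $V_1,V_2,V_3$, one around each singular fiber, lying over the faces of a theta graph. Let $\tau$ be a spanning arc of the annulus $V_1\cap V_2$. Then $(V_1\cup V_2)-\mathrm{nd}(\tau)$ and $V_3\cup\mathrm{nd}(\tau)$ are handlebodies of genus two. The cores of $V_1$ and $V_2$ give a free basis for the first. For the second, take the core of $V_3$ and the union of $\tau$ with a spanning arc of $V_1\cap V_3$. This last loop lies on $\partial V_1$ and meets a fiber once. So each of the four loops maps to a generator of a cone group of $\Delta$. A stabilization adds to each basis an element which is trivial in $\pi_1(P)$. Finally, every free basis of a handlebody group is the image of $b_1,\dots,b_g$ for a standard system in which the $a_i$ are meridians, because every automorphism of the free group is induced by a diffeomorphism of the handlebody.
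\end{proof}

We fix $\alpha$ and $\beta$ for the rest of the paper. We also fix a curve $\gamma$, disjoint from $\alpha$, which cobounds with $\alpha_1$ and $\alpha_2$ a pair of pants $F\subset\Sig$ missing the other curves of $\alpha$.

\section{Probabilistic input}\label{sec:prob}
Until section~\ref{sec:torelli}, the support of $\mu$ generates the mapping class group. Its elements are called \emph{letters}.

\subsection{Expansion along Lagrangians}
\begin{lem}\label{lem:matrices}
Let $t_1,t_2,\dots$ be independent with law $\mu$.
\begin{enumerate}
\item There are $\la,c_1,C_1>0$ such that for every Lagrangian $\Lambda\subset V$ and every $m$, the probability that $|t_m\cdots t_1v|<e^{\la m}|v|$ for some $v\in\Lambda$ is at most $C_1e^{-c_1m}$.
\item There are $K_1,m_1$ such that for every Lagrangian $\Lambda$ and every $m\geq m_1$, with probability at least $19/20$ all $v\in t_m\cdots t_1\Lambda$ satisfy $|v|\leq K_1\min(|v(\alpha)|,|v(\beta)|)$.
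\end{enumerate}
\end{lem}
\begin{proof}
We use standard facts on products of random matrices \cite{BL,BQ}. The letters generate $\mathrm{Sp}_{2g}(\Z)$, which is Zariski dense. So the Lyapunov exponents satisfy $\la_1>\dots>\la_g>0$, and the action on the primitive part of $\wedge^gV$ is strongly irreducible and proximal. The unit Pl\"ucker vector $w$ of $\Lambda$ lies in this part. For $A=t_m\cdots t_1$, the least singular value of $A|_\Lambda$ is at least $|(\wedge^gA)w|/\|\wedge^{g-1}A\|$. By the large deviation theorem, which is uniform in $w$, for any $\epsilon>0$ the inequalities
$$|(\wedge^gA)w|\geq e^{(\la_1+\dots+\la_g-\epsilon)m},\qquad \|\wedge^{g-1}A\|\leq e^{(\la_1+\dots+\la_{g-1}+\epsilon)m}$$
fail with exponentially small probability. This gives (1) with $\la=\la_g/2$.

The law of $A\Lambda$ converges, uniformly in $\Lambda$, to the stationary measure, which gives mass zero to every hyperplane in Pl\"ucker space. The Lagrangians which are not transverse to $\Lambda_{H_\alpha}$ or to $\Lambda_{H_\beta}$ lie in two such hyperplanes. This gives (2).
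\end{proof}

\subsection{Regular occurrences of a word}
Given $s_1,\dots,s_n$, put $H_k^-=(s_1\cdots s_k)^{-1}H$ and $H_k^+=s_{k+1}\cdots s_nH'$, so that $Y_n\cong Y(H_k^-,H_k^+)$. A \emph{trajectory} is a sequence in $V$ with $v_k=s_k^{-1}v_{k-1}$. It is a \emph{left} trajectory if $v_0\in\Lambda_H$, or equivalently $v_k\in\Lambda_{H^-_k}$. It is a \emph{right} trajectory if $v_n\in\Lambda_{H'}$.

\begin{defn}
Fix $K\geq1$. An index $k$ is \emph{left regular} if every left trajectory satisfies
\begin{align}
|v_j|&\leq Ke^{-\la|i-j|+\la|k-j|/8}\,|v_i|\qquad(0\leq j\leq i\leq k),\label{eq:decay}\\
|v_k|&\leq K\min\big(|v_k(\alpha)|,|v_k(\beta)|\big).\label{eq:transverse}
\end{align}
It is \emph{right regular} if every right trajectory satisfies \eqref{eq:transverse}, and \eqref{eq:decay} for $k\leq i\leq j\leq n$. A \emph{regular occurrence} of a word $W$ of length $\ell$ is a subword $s_{k+1},\dots,s_{k+\ell}$ which spells $W$, with $k$ left regular and $k+\ell$ right regular.
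\end{defn}

\begin{prop}\label{prop:regular}
There is a constant $K$ with the following property. For every word $W$ and every $D_0$ there are $c,C>0$ such that, with probability at least $1-Ce^{-cn}$, the random word contains at least $cn$ regular occurrences of $W$, any two of which are separated by at least $D_0$ letters.
\end{prop}

It is essential that $K$ is chosen before $W$.

\begin{proof}
Let $e^a$ bound the norms of the letters on $V$, and put $\theta=\la/(8a+8\la)$. Call an interval $(j,i]$ of length $m=i-j$ \emph{bad} if $|v_i|<e^{\la m}|v_j|$ for some left trajectory. Given $s_1,\dots,s_j$, this has probability at most $C_1e^{-c_1m}$. Choose $m_0$ with
$$\sum_{m>m_0}(m/\theta)\,C_1e^{-c_1m}\leq 1/20,$$
and set $K=\max(K_1,e^{(a+\la)m_0})$. Say that a bad interval $(j,i]$ of length $m>m_0$ \emph{shadows} $k$ if $i\leq k<j+m/\theta$. Since $|v_j|\leq e^{am}|v_i|$ always holds, inequality \eqref{eq:decay} can fail only for an interval which shadows $k$.

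Let $\ell$ be the length of $W$ and $p>0$ its probability. Take a large integer $D\geq3(\ell+m_1+D_0)$, and consider the \emph{sites} $k=qD$ for $1\leq q\leq Q=\lfloor n/D\rfloor-1$. Call an interval \emph{short} if its length is at most $\theta D/3$, and \emph{long} otherwise.

Let $Z_q$ be the event that the $\ell$ letters following $qD$ spell $W$. Let $E_q$ be the event that $qD$ is shadowed by a short interval, or that \eqref{eq:transverse} fails at $qD$ for a left trajectory. A short interval which shadows $qD$ begins after $qD-D/3$. So, conditionally on the first $(q-1)D+\ell$ letters, $E_q$ has probability at most $1/10$. As $E_q$ depends only on the first $qD$ letters, the conditional probability of $Z_q\cap E_q$ is at most $p/10$. By Azuma's inequality, outside an exponentially unlikely event, at least $0.9pQ$ of the events $Z_q$ and at most $0.2pQ$ of the events $Z_q\cap E_q$ occur.

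Now choose disjoint long bad intervals greedily, in order of decreasing length. Every long bad interval meets a chosen one which is at least as long. The indices shadowed by intervals of length at most $m$ which meet a chosen interval of length $m$ lie in an interval of length $3m/\theta$. This contains at most $6m/(\theta D)$ sites. Hence, if more than $pQ/8$ sites are shadowed by long intervals, the chosen intervals have total length at least $p\theta QD/48$, which exceeds $p\theta n/100$ for large $n$. By successive conditioning, given disjoint intervals of lengths $m_r$ are all bad with probability at most $\prod_rC_1e^{-c_1m_r}$. Summing over all families, the probability in question is at most
$$e^{-c_1p\theta n/200}\Big(1+\sum_{m>\theta D/3}C_1e^{-c_1m/2}\Big)^n.$$
This decays exponentially once $D$ is large.

Reading the word backwards gives the same two estimates for right regularity of the indices $qD+\ell$. At least $(0.9-0.4-0.25)pQ=pQ/4$ sites therefore give regular occurrences.
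\end{proof}

We fix this value of $K$ from now on.

\section{Cohomology classes of bounded norm}\label{sec:norm}
\subsection{Stacks}
For $\mathbf c=\alpha$, $\beta$ or $\alpha\cup\gamma$, let $X_{\mathbf c}=\Sig\times[-1,1]-\mathrm{nd}(\mathbf c\times\{0\})$. On the torus around a curve $c\in\mathbf c$, let $\sigma_c$ be the push-off of $c$ along $\Sig$ and let $\eta_c$ be the meridian. We orient $\eta_c$ so that filling along $\eta_c+m\sigma_c$ has the effect of the twist $T_c^m$. The bases $(\sigma_c,\eta_c)$ then all have the same orientation relative to the boundary orientation.

A \emph{stack} is a manifold $M$ obtained by gluing \emph{blocks} in a row along copies of $\Sig$. The first block is $H$ and the last is $H'$. Each of the others is the mapping cylinder of a letter or one of the three manifolds $X_{\mathbf c}$. For $\xi\in H^1(M;\Q)$ put
$$\|\xi\|=x(\xi)+\sum_c|\xi(\eta_c)|,$$
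where $c$ runs over all drilled curves. There are finitely many types of blocks, and we fix a norm on the first cohomology of each.

\begin{lem}\label{lem:cocycle}
There is a constant $C_2$ such that $\|\xi\|\leq C_2\sum_X\big|\xi|_X\big|$ for every stack and every class $\xi$. The sum is over the blocks.
\end{lem}
\begin{proof}
Fix a triangulation of $\Sig$ and a linear choice of simplicial cocycles representing $H^1(\Sig;\Q)$. Triangulate each type of block $X$, extending this triangulation on its copies of $\Sig$. Make a linear choice of cocycles representing $H^1(X;\Q)$. After adding coboundaries, these restrict to the chosen cocycles on the copies of $\Sig$. The cocycles representing the classes $\xi|_X$ then glue to a cocycle $z$ on $M$, which represents $\xi$ because $\Sig$ is connected.

After scaling, $z$ is integral. It defines a map $M\to\R/\Z$ which is affine on simplices and sends the vertices to $0$. The preimage of $1/2$ is a normal surface dual to $\xi$, meeting each edge $e$ in $|z(e)|$ points. Its number of normal arcs bounds $x(\xi)$, and the number in $X$ is at most a constant times $|\xi|_X|$. The bound on $\xi(\eta_c)$ is immediate.
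\end{proof}

\begin{prop}\label{prop:bounded}
There are constants $B$ and $D_0$, independent of $n$ and $W$, with the following properties.
\begin{enumerate}
\item Let $M$ be the stack obtained from $s_1,\dots,s_n$ by replacing one regular occurrence of $W$ with $X_{\alpha\cup\gamma}$. There are $\xi_1,\dots,\xi_g\in H^1(M;\Q)$ with $\xi_i(\sigma_{\alpha_j})=\delta_{ij}$ and $\|\xi_i\|\leq B$.
\item Let $M$ be obtained by replacing $r\geq1$ regular occurrences of $W$, separated by at least $D_0$ letters, each with $X_\alpha$ followed by $X_\beta$. Then the $2gr$ curves $\sigma_c$ form a basis of $H_1(M;\Q)$, and the dual basis satisfies $\|\xi_c\|\leq B$.
\end{enumerate}
\end{prop}
\begin{proof}
The surface $\Sig-\alpha$ is connected and planar. By the Mayer--Vietoris sequence, a class on $X_\alpha$ is thus the same as a pair $v,v'$ of classes on its two copies of $\Sig$ with $v(\alpha)=v'(\alpha)$. The same holds for $X_\beta$. A class on a run of letters is a trajectory.

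If $k$ is left regular, there is a unique left trajectory with any prescribed value of $v_k(\alpha)$, and
\begin{equation}\label{eq:geometric}
|v_i|\leq K^2e^{-7\la|k-i|/8}\,|v_k(\alpha)|\qquad(i\leq k).
\end{equation}
The same is true for right trajectories at a right regular index, and with $\beta$ in place of $\alpha$. For (1), take the left and the right trajectory whose value on $\alpha$ at the occurrence is the $i$-th unit vector. Join them across $X_\alpha$, restrict to $X_{\alpha\cup\gamma}$, and apply lemma~\ref{lem:cocycle}.

For (2), consider the run of letters between two consecutive occurrences. It starts at a right regular index $j$ and ends at a left regular index $k\geq j+D_0$. Let $v=v^-+v^+$ be the sum of a left and a right trajectory. If $D_0$ is large, \eqref{eq:geometric} gives
$$|v^-_j(\beta)|\leq\tfrac12|v_k^-(\alpha)|\qquad\text{and}\qquad|v_k^+(\alpha)|\leq\tfrac12|v_j^+(\beta)|.$$
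It follows that $|v_k^-(\alpha)|+|v_j^+(\beta)|\leq2\big(|v_k(\alpha)|+|v_j(\beta)|\big)$. By a dimension count, every trajectory is such a sum and $v\mapsto(v_j(\beta),v_k(\alpha))$ is an isomorphism onto $\R^{2g}$. Moreover,
$$\sum_{i=j}^k|v_i|\leq\frac{2K^2}{1-e^{-7\la/8}}\big(|v_j(\beta)|+|v_k(\alpha)|\big).$$
For the first and the last run, the corresponding statement is \eqref{eq:geometric}. On the surface between $X_\alpha$ and $X_\beta$, the map $v\mapsto(v(\alpha),v(\beta))$ is an isomorphism because $P$ is a homology sphere. So a class on $M$ is freely and uniquely determined by its values on the $\sigma_c$. The class $\xi_c$ vanishes on all but one run of letters, and lemma~\ref{lem:cocycle} bounds its norm.
\end{proof}

\subsection{Filling some of the tori}
\begin{lem}\label{lem:correct}
Let $J$ be a set of drilled curves in a stack, and let $\xi_c$, $c\in J$, be classes with $\|\xi_c\|\leq B$ and $\xi_c(\sigma_{c'})=\delta_{cc'}$ for $c'\in J$. Let $|N_c|\geq2B$. If $\xi(\sigma_c)=0$ for all $c\in J$, there is a unique class $\xi^J=\xi+\sum_{c\in J}y_c\xi_c$ which vanishes on all the slopes $\eta_c+N_c\sigma_c$, $c\in J$. It satisfies $\|\xi^J\|\leq2\|\xi\|$.
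\end{lem}
\begin{proof}
The equations are $N_cy_c+\sum_{c'}y_{c'}\xi_{c'}(\eta_c)=-\xi(\eta_c)$. The matrix $(\xi_{c'}(\eta_c))$ has norm at most $B$ as an operator on $\ell^1(J)$. So there is a unique solution, and $B\sum_c|y_c|\leq\|\xi\|$.
\end{proof}

\section{The foliation associated with a pair of pants}\label{sec:foliation}
\subsection{Changing the boundary holonomy}
Let $F$ be a pair of pants. Let $u:F\to\R/\Z$ restrict to a covering of degree $e_i$ on the boundary curve $\sigma_i$, where $(e_1,e_2,e_3)=\pm(1,1,-2)$. The level sets of $(p,z)\mapsto u(p)+z$ form the \emph{linear foliation} of $F\times\R$. Its leaves on the annulus $\sigma_i\times\R$ are parametrized by $\R/e_i\Z$.

\begin{lem}\label{lem:holonomy}
For every $b$ there is an $h_0(b)$ with the following property. Let $f_1,f_2,f_3$ be increasing homeomorphisms of $\R$ with $f_i(y+e_i)=f_i(y)+e_i$ and $|f_i(y)-y|\leq b$. Suppose that $u^{-1}(0)$ consists of arcs which cut $F$ into a single disk. Then the linear foliation can be changed inside any slab $F\times[z_0,z_0+h_0]$ so that it remains transverse to the vertical direction and its lifted holonomy up the annulus $\sigma_i\times[z_0,z_0+h_0]$ is $f_i$. Every leaf which meets the region of change meets $\partial F\times\R$, and some leaf meets all three annuli.
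\end{lem}
\begin{proof}
Each linear leaf is a copy of the infinite cyclic cover $\widehat F$ determined by $u$. The $m$-fold cyclic cover of $F$ has Euler characteristic $-m$ and at most four boundary components, so its genus tends to infinity. Cutting it along two arcs gives a subsurface of $\widehat F$. Hence $\widehat F$ contains once-punctured tori $U_1,U_2,U_3$ such that $U_i\cap\partial\widehat F$ is a single arc $\delta_i$ lying over $\sigma_i$. The cover is a chain of copies of the disk $F-u^{-1}(0)$, each of height one, and we may take the $U_i$ inside a universally bounded number of consecutive copies.

Translating $U_i$ vertically through an interval $I$ of length at most $1/2$ sweeps out an embedded flow box $U_i\times I$ of bounded height. Every increasing homeomorphism $f$ of $I$ is conjugate to $f^2$, and is therefore a commutator. So the product foliation of the box can be replaced by a flat $I$-bundle which is unchanged along $(\partial U_i-\delta_i)\times I$ and has holonomy $f$ along $\delta_i$. All of its leaves meet $\delta_i\times I$. Thus a slab of bounded height realizes any homeomorphism of $\R/e_i\Z$ supported in an interval of length at most $1/2$, without affecting the other two annuli.

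By interpolating linearly between the identity and $f_i$, we write $f_i$ as a product of at most $20b+1$ periodic homeomorphisms, each moving points by at most $1/20$. Each factor is a product of at most eight homeomorphisms supported in intervals of length at most $1/2$: first move the points of $\frac12\Z$ back into place, and then treat the intervals between them. We realize all these in disjoint slabs. Finally, we leave one more slab of bounded height unchanged, so that it contains a piece of a leaf which meets all three annuli.
\end{proof}

\subsection{Proof of the filling criterion}
\begin{proof}[Proof of theorem~\ref{thm:pants}]
\emph{Step 1: reductions.} Every closed orientable surface in $M$ separates, as $Y$ is a rational homology sphere. No sphere separates one torus $T_i$ from the other two. Otherwise, surgering $F$ along it would show that $\sigma_i$ is null-homologous, while $\xi(\sigma_i)\neq0$. So $M=M'\#Y'$ with $M'$ irreducible and $Y'$ closed. The circles in which $F$ meets the summing sphere are inessential in $F$, for the same reason. Surgering $F$ and the surfaces dual to $\xi$ along this sphere, we see that $M'$ satisfies the hypotheses on $M$. If the filling of $M'$ has a taut foliation then it is not $S^3$, and the irreducibility of $Y$ gives $Y'=S^3$. We may thus assume that $M$ is irreducible. Its boundary is then incompressible.

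Let $\phi\in H^1(M;\Z)$ be dual to $F$, so that $\phi(\sigma_i)=0$ and $\phi(\eta_i)=1$. A surface dual to $\phi$ has an odd number of essential boundary curves, none of which bounds a disk. Hence $x(\phi)=1$. The function $t\mapsto x(\xi+t\phi)$ is convex and piecewise linear, with slopes in $\{-1,0,1\}$. Its value is at most $B$ at $t=0$ and is always at least $t-B$. Its slope is therefore $1$ for $t>2B$. Fix the least integer $k>2B$, and put $\xi'=\xi+k\phi$ and $h=2N-k$. Then
\begin{equation}\label{eq:linear}
x(\xi+2N\phi)=x(\xi')+h.
\end{equation}

\emph{Step 2: a norm-minimizing surface.} Choose a positive integer $d$ with $d\xi'$ integral. Let $S_0$ be an incompressible norm-minimizing surface dual to $d\xi'$. We may assume that it has no closed components and that its boundary is essential, coherently oriented on each torus, and meets $\partial F$ minimally. By coherence, the arcs of $S_0\cap F$ are $d$ arcs from $\sigma_1$ to $\sigma_3$ and $d$ arcs from $\sigma_2$ to $\sigma_3$. They cut $F$ into disks, so any circles of intersection can be removed by an isotopy.

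Choose $u:F\to\R/\Z$ representing $\xi|_F$, restricting to coverings on the boundary, and having these arcs as the transverse preimage of $\frac1d\Z$. Then $u^{-1}(0)$ consists of one arc of each kind, and these cut $F$ into a disk. Let $F\times[0,h]$ be a product neighborhood of $F$ in which $S_0$ is vertical, with $z$ increasing along the co-orientation. Let $S$ agree with $S_0$ outside this neighborhood, and with
$$\big\{(p,z)\ \big|\ u(p)+z\in\tfrac1d\Z\big\}$$
inside it. This is the oriented sum of $S_0$ with $dh$ copies of $F$. It is dual to $d(\xi+2N\phi)$, its boundary is essential and coherent, and it has no closed components or disks. Since $-\chi(S)=d\,x(\xi')+dh$, it is norm-minimizing by \eqref{eq:linear}. It is also incompressible, as it has no torus components and $\partial M$ is incompressible.

\emph{Step 3: a foliation of $M$.} By (G1), cutting $M$ along $S$ gives a taut sutured manifold. The rectangles $\delta\times[\frac jd,\frac{j+1}d]$, where $\delta$ is an arc of $S_0\cap F$ and $0\leq j<dh$, are product disks in it. They cut off product balls, one between any two consecutive sheets of $S$ over each disk of $F-S_0$. These balls cover $F\times[1,h-1]$. What remains is a taut sutured manifold $M_1$.

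Give the balls the linear foliation, and give $M_1$ a foliation as in (G2). On the sutures of $M_1$ this foliation is a suspension, since there are no Reeb annuli. After an isotopy it thus agrees with the linear foliation on the finitely many disjoint rectangles along which balls are attached. Gluing back along the rectangles and along $S$, we obtain a co-oriented foliation of $M$ which is transverse to $\partial M$, contains $S$ as a union of leaves, and is linear on $F\times[1,h-1]$.

\emph{Step 4: the boundary slopes.} The closed leaves $\partial S\cap T_i$ and the transversal $\sigma_i\times\{1\}$ cut $T_i$ into rectangles, each of which is necessarily foliated as a product. So there is a first return map to this transversal. Lift it to a homeomorphism $r_i$ of $\R$, using the class $\eta_i-(2N/e_i)\sigma_i$ to identify consecutive lifts of the transversal. Thus $r_i$ is the identity precisely when all leaves on $T_i$ are closed curves of this slope. Since
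$$(\xi+2N\phi)\big(\eta_i-(2N/e_i)\sigma_i\big)=\xi(\eta_i),$$
the map $r_i$ translates the points coming from $\partial S$ by $\pm\xi(\eta_i)$. These points have spacing $1/d$, and so $|r_i(y)-y|\leq B+1$ for all $y$.

Choose $N_0$ so that $h\geq h_0(B+1)+4$ whenever $N\geq N_0$. This depends only on $B$. Apply lemma~\ref{lem:holonomy} in $F\times[2,h-2]$ with $f_i=r_i^{-1}$. The new foliation meets each $T_i$ in circles of the filling slope, and extends over $Y$ by meridian disks.

\emph{Step 5: tautness.} A leaf which meets $T_i$ crosses the core of the $i$-th filling torus, which is a closed transversal. A leaf which misses $\partial M$ misses the region of change, the product balls and $S$. It is thus an interior leaf of $M_1$. By (G2) it meets a closed transversal, or a transverse arc in $M_1$ with ends on $S$. Both ends of such an arc lie on leaves which meet $\partial M$. Since one leaf meets all three tori, the arc can be completed to a loop by leafwise paths and positively oriented pieces of the cores. A small perturbation of this loop is a closed transversal through the given leaf.
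\end{proof}

\section{Floer homology and large surgeries}\label{sec:floer}
\subsection{A single filling}
\begin{lem}\label{lem:large}
Let $M$ be a rational homology solid torus and $(\sigma,\eta)$ a basis of $H_1(\partial M;\Z)$. Suppose that $\xi\in H^1(M;\Q)$ has $\xi(\sigma)=1$ and $\xi(\eta)=\nu\neq0$. Then
$$\varrho(M(\eta))\geq\Big(1-\frac{x(\xi)+2}{|\nu|}\Big)\varrho(M(\sigma)).$$
\end{lem}
\begin{proof}
Put $Z=M(\sigma)$, with core $L$. Then $|H_1(M(\eta))|=|\nu|\,|H_1(Z)|$. The statement does not depend on orientations, so we may assume that $\nu>0$ and that $M(\eta)$ is a positive Morse surgery on $L$.

We recall the surgery formula \cite[Theorem 6.1]{OS3}. Each relative $\mathrm{Spin}^c$ structure $\mathfrak r$ of $(Z,L)$ has an underlying structure $[\mathfrak r]$ on $Z$ and an Alexander grading $A(\mathfrak r)\in\Q$, with $A(\mathfrak r+\mathrm{PD}[c])=A(\mathfrak r)+\xi(c)$. The structures over a given one on $Z$ form an orbit of $\mathrm{PD}[\sigma]$. The group $\HF(M(\eta))$ is the homology of the mapping cone of
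$$v+h:\bigoplus_{\mathfrak r}\widehat A_{\mathfrak r}\longrightarrow\bigoplus_{\mathfrak r}\widehat B_{\mathfrak r},\qquad
v(\widehat A_{\mathfrak r})\subset\widehat B_{\mathfrak r},\quad h(\widehat A_{\mathfrak r})\subset\widehat B_{\mathfrak r+\mathrm{PD}[\eta]},$$
where $H_*(\widehat B_{\mathfrak r})=\HF(Z,[\mathfrak r])$. Let $[A_-,A_+]$ be the smallest interval supporting $\widehat{\mathrm{HFK}}(Z,L)$. On homology, $v$ is an isomorphism and $h$ is zero when $A(\mathfrak r)>A_+$, and their roles are exchanged when $A(\mathfrak r)<A_-$. The adjunction inequality gives $A_+-A_-\leq x(\xi)+1$ \cite{Ni1}.

The cone splits over the orbits of $\mathrm{PD}[\eta]$. If $A_+<A(\mathfrak r)<A_-+\nu$, the orbit of $\mathfrak r$ misses $[A_-,A_+]$ and contributes a copy of $\HF(Z,[\mathfrak r])$. Distinct $\mathfrak r$ in this range lie in distinct orbits. Over each $\mathrm{Spin}^c$ structure on $Z$ there are at least $\nu-(A_+-A_-)-1$ of them. Hence $\dim\HF(M(\eta))\geq(\nu-x(\xi)-2)\dim\HF(Z)$.
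\end{proof}

\subsection{Proof of the first two parts of the main theorem}
\begin{proof}[Proof of theorem~\ref{thm:main}, part (2)]
Take $B$ and $D_0$ from proposition~\ref{prop:bounded}. Choose $N>4B+2$ such that
$$\kappa:=1-\frac{2B+2}{N-2B}\qquad\text{satisfies}\qquad\kappa^{2g}\geq\frac23.$$
Let $W$ be a word representing $T_\alpha^{-N}T_\beta^{N}$. By proposition~\ref{prop:regular} we may assume that there are $r\geq cn$ regular occurrences of $W$ separated by at least $D_0$ letters. Let $M$ be the stack of proposition~\ref{prop:bounded}(2). Then $Y_n$ is the filling of $M$ along slopes $\eta_c\pm N\sigma_c$.

Let $Z$ be the filling along the slopes $\sigma_c$. It is a rational homology sphere, because these curves form a basis of $H_1(M;\Q)$. This filling turns $X_\alpha$ into the connected sum of two copies of $H_\alpha$, and similarly for $X_\beta$. So $Z$ has $r$ connected summands equal to $Y(H_\alpha,H_\beta)=P$. Since $\varrho$ is multiplicative and at least one, $\varrho(Z)\geq3^r$.

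We pass from $Z$ to $Y_n$ by changing one filling at a time. By the uniqueness in lemma~\ref{lem:correct}, applied to $\xi=0$, all the closed manifolds which appear are rational homology spheres. This includes $Y_n$. Suppose that the curves in $J$ have been treated and that $c$ is next. The class $\xi_c^J$ extends over the current fillings of all tori other than that of $c$. It takes the value $1$ on $\sigma_c$, has Thurston norm at most $2B$, and has absolute value at least $N-2B$ on the new slope. By lemma~\ref{lem:large}, this step multiplies $\varrho$ by at least $\kappa$. Thus $\varrho(Y_n)\geq\kappa^{2gr}3^r\geq2^r$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:main}, part (1)]
By the preceding proof and theorem~\ref{thm:distance}, we may assume that $Y_n$ is an irreducible rational homology sphere. Choose an integer $N\geq\max(B,N_0)$, where $N_0$ is given by theorem~\ref{thm:pants} for the constant $4B$. Let $W$ represent $T_\alpha^{2N}T_\gamma^{-N}$. By proposition~\ref{prop:regular} we may assume that $W$ has a regular occurrence.

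In the stack of proposition~\ref{prop:bounded}(1), fill the tori of $\alpha_3,\dots,\alpha_g$ along $\eta_c+2N\sigma_c$. The result $M$ has three boundary tori and contains the pair of pants $F$. Orient the curves $\sigma_i$ and $\eta_i$ on these tori as in theorem~\ref{thm:pants}. The three bases $(\sigma_i,\eta_i)$ are then coherently oriented. So $Y_n$ is the filling of $M$ along $\eta_i+\epsilon m_i\sigma_i$, where $(m_1,m_2,m_3)=(2N,2N,-N)$ and the sign $\epsilon$ does not depend on $i$.

Apply lemma~\ref{lem:correct} to $\pm\xi_1\pm\xi_2$, with $J=\{\alpha_3,\dots,\alpha_g\}$. For suitable signs this gives a class $\xi$ on $M$ with $\xi(\sigma_1)=\xi(\sigma_2)=-\epsilon$, and with $x(\xi)$ and all $|\xi(\eta_i)|$ at most $4B$. Since $\xi(\partial F)=0$ we have $\xi(\sigma_3)=2\epsilon$. Thus $\epsilon m_i=-2N/\xi(\sigma_i)$, and theorem~\ref{thm:pants} applies.
\end{proof}

\section{Representations and left orders}\label{sec:orders}
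Remove a disk from $\Sig$, and represent the letters and the twists by diffeomorphisms which fix it. They act by diffeomorphisms on the manifold $\mathrm{Hom}(\pi_1(\Sig-\text{disk}),G)\cong G^{2g}$. This action preserves the subset $\mathcal R=\mathrm{Hom}(\pi_1\Sig,G)$ and fixes the trivial representation. The tangent space at that point is $V\otimes\g$, and the derivative of $f$ is $f\otimes1$. The representations which extend over a handlebody $H_1$ form a submanifold $\mathcal L_{H_1}\cong G^g$ contained in $\mathcal R$, and $\mathcal L_{fH_1}=f\mathcal L_{H_1}$. The representations of $\pi_1Y(H_1,H_2)$ are the points of $\mathcal L_{H_1}\cap\mathcal L_{H_2}$.

\subsection{The analytic input}
Fix a chart at the trivial representation, with values in $V\otimes\g$ and derivative the identity.

\begin{lem}\label{lem:disk}
There are $\epsilon_0,C_3>0$, independent of the word and of $k$, with the following property. If $k$ is left regular, there is a continuous map
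$$\psi:\big\{\zeta\in\Lambda_{H_k^-}\otimes\g\ \big|\ |\zeta|\leq\epsilon_0\big\}\longrightarrow\mathcal L_{H_k^-}\qquad\text{with}\qquad|\psi(\zeta)-\zeta|\leq C_3|\zeta|^2.$$
The same holds for $H_k^+$ if $k$ is right regular.
\end{lem}
\begin{proof}
Changing the chart only changes the constants. We use exponential coordinates for generators adapted to $H$, in which $\mathcal L_H$ is the linear subspace $\Lambda_H\otimes\g$. In this proof, $C$ denotes constants which are independent of the word and of $k$.

The letter $s_j^{-1}$ acts near $0$ by $z\mapsto A_jz+Q_j(z)$, where $A_j$ is linear, $Q_j(0)=0$ and
$$|Q_j(z)-Q_j(w)|\leq C\max(|z|,|w|)\,|z-w|.$$
Let $E_j=\Lambda_{H_j^-}\otimes\g$, and write $z=(z',z'')$ according to $E_j\oplus E_j^\perp$. Then $A_j=\left(\begin{smallmatrix}P_j&R_j\\0&S_j\end{smallmatrix}\right)$. Put $P_{ij}=P_i\cdots P_{j+1}$ and $S_{ij}=S_i\cdots S_{j+1}$. The symplectic form identifies $V/\Lambda$ isometrically with the dual of any Lagrangian $\Lambda$. So \eqref{eq:decay} gives
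$$\|S_{ij}\|=\|P_{ij}^{-1}\|\leq Ke^{-\la(i-j)+\la(k-j)/8}.$$

Given $\zeta\in E_k$ and vectors $q_1,\dots,q_k$, the linear problem $z_j=A_jz_{j-1}+q_j$, $z_0''=0$, $z_k'=\zeta$ has the unique solution
$$z_i''=\sum_{1\leq j\leq i}S_{ij}q_j'',\qquad z_j'=P_{kj}^{-1}\zeta-\sum_{j<i\leq k}P_{ij}^{-1}\big(R_iz_{i-1}''+q_i'\big).$$
If $|q_j|\leq q\,e^{-\la(k-j)}$ for all $j$, summing geometric series gives
$$|z_i''|\leq Cq\,e^{-7\la(k-i)/8}\qquad\text{and then}\qquad|z_j'|\leq C(|\zeta|+q)\,e^{-3\la(k-j)/4}.$$
In the norm $\|z\|_*=\max_je^{\la(k-j)/2}|z_j|$ we thus have $\|z\|_*\leq C(|\zeta|+q)$.

Let $\Phi_\zeta(w)$ be the solution for $q_j=Q_j(w_{j-1})$. The estimates show that $\|\Phi_\zeta(0)\|_*\leq C|\zeta|$ and
$$\|\Phi_\zeta(w)-\Phi_\zeta(\tilde w)\|_*\leq C\max(\|w\|_*,\|\tilde w\|_*)\,\|w-\tilde w\|_*.$$
For small $|\zeta|$, the map $\Phi_\zeta$ is therefore a contraction of a fixed small ball. Its fixed point $z$ depends continuously on $\zeta$ and satisfies $\|z-\Phi_\zeta(0)\|_*\leq C|\zeta|^2$. It is an orbit of the non-linear action, and $z_0\in\mathcal L_H$. Hence $\psi(\zeta):=z_k$ lies in $\mathcal L_{H_k^-}$. The last term of $\Phi_\zeta(0)$ is $\zeta$, which gives the estimate.
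\end{proof}

\subsection{Proof of the last part of the main theorem}
\begin{proof}[Proof of theorem~\ref{thm:main}, part (3)]
Take the generators $a_i,b_i$ for $\alpha$ given by lemma~\ref{lem:model}. For $X\in\g^g$ let $e_\alpha(X)\in\mathcal L_{H_\alpha}$ be the representation $a_i\mapsto1$, $b_i\mapsto\exp X_i$. Then $e_\alpha$ maps some closed ball $D_\alpha\subset\g^g$ diffeomorphically onto a neighborhood of $\rho_0$ in $\mathcal L_{H_\alpha}$. Define $e_\beta$ and $D_\beta$ in the same way.

As $\rho_0$ fixes no vector in $\g$, the space $\mathcal R$ is a manifold of dimension $6g-3$ near $\rho_0$ \cite{Go}. The tangent spaces of $\mathcal L_{H_\alpha}$ and $\mathcal L_{H_\beta}$ at $\rho_0$ have dimension $3g$. They meet in the space of cocycles $Z^1(\pi_1P;\g)$, which has dimension $3$. So the two submanifolds are transverse in $\mathcal R$. In a chart of $\mathcal R$, the map $(X,X')\mapsto e_\alpha(X)-e_\beta(X')$ thus restricts to a diffeomorphism from some $(6g-3)$-ball onto a neighborhood of $0$. By degree theory there is a $\delta>0$ with the following property: any continuous maps $D_\alpha\to\mathcal R$ and $D_\beta\to\mathcal R$ which are $\delta$-close to $e_\alpha$ and $e_\beta$ have a common value, so close to $\rho_0$ that it is non-abelian.

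Let $k$ be left regular. The twist $T_\alpha$ fixes $\rho(a_i)$ and replaces $\rho(b_i)$ by $\rho(b_i)\rho(a_i)^{\pm1}$. For $X\in D_\alpha$, let $\zeta\in\Lambda_{H_k^-}\otimes\g$ be the vector with $\zeta(a_i)=\pm X_i/N$, with the same signs. By \eqref{eq:transverse} it exists, is linear in $X$, and is $O(1/N)$. By lemma~\ref{lem:disk}, for large $N$ the representation $\psi(\zeta)$ is defined and sends
$$a_i\mapsto\exp\big(\pm X_i/N+O(N^{-2})\big),\qquad b_i\mapsto\exp\big(O(N^{-1})\big).$$
It follows that $T_\alpha^N\psi(\zeta)=e_\alpha(X)+O(1/N)$. All implied constants are independent of the word and of $k$. The same holds for $T_\beta^N$ and $e_\beta$ at a right regular index.

Fix $N$ so that these errors are less than $\delta$, and let $W$ represent $T_\alpha^{-N}T_\beta^N$. By proposition~\ref{prop:regular} we may assume that $W$ has a regular occurrence $s_{k+1},\dots,s_{k+\ell}$. Then
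$$Y_n\cong Y\big(T_\alpha^NH_k^-,\,T_\beta^NH_{k+\ell}^+\big),$$
and we have shown that $T_\alpha^N\mathcal L_{H_k^-}$ and $T_\beta^N\mathcal L_{H_{k+\ell}^+}$ contain a common non-abelian representation. The group $G$ is left-orderable, and we may assume that $Y_n$ is irreducible. The fundamental group of a closed orientable irreducible three-manifold is left-orderable as soon as it has a non-trivial homomorphism to a left-orderable group \cite[Theorem 1.1]{BRW}. This completes the proof of theorem~\ref{thm:main}.
\end{proof}

\section{The surgery triangle and random homology spheres}\label{sec:torelli}
Let $c\subset\Sig$ be an essential separating curve which bounds disks in both $H$ and $H'$. The twist $T_c$ belongs to the Torelli group.

\begin{lem}\label{lem:triangle}
Let $f,f'$ be elements of the Torelli group such that $(H,fH')$ and $(H,f'H')$ have distance at least $2$. Put $Z_m=Y(H,fT_c^mf'H')$. Then
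$$\dim\HF(Z_m)+\dim\HF(Z_{m'})\geq|m-m'|.$$
\end{lem}
\begin{proof}
The $Z_m$ are the $\pm1/m$ surgeries on $c\subset Y(f^{-1}H,f'H')$. Let $Z_\infty$ be the zero surgery. It is obtained by adding a $2$-handle along $c$ to each of $f^{-1}H$ and $f'H'$, and gluing the results along their boundaries. By the distance hypothesis, $c$ meets every meridian of both handlebodies. The handle addition lemma \cite[Lemma 2.1.1]{CGLS} then shows that both pieces are irreducible with incompressible boundary. Hence $Z_\infty$ is irreducible.

Twisted Floer homology detects non-separating spheres \cite{Ni2,AL}. As $Z_\infty$ has none, the twisted group $\underline{\HF}(Z_\infty;\F[t^{\pm1}])$ has positive rank over $\F[t^{\pm1}]$. For $q=|m-m'|>0$, the group $\underline{\HF}(Z_\infty;\F[t]/(t^q-1))$ therefore has dimension at least $q$. This group fits in an exact triangle with $\HF(Z_m)$ and $\HF(Z_{m'})$ by \cite[\S9]{OS1}; see also \cite[\S3]{HM} and the general surgery triangle of \cite{AE}.
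\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:torelli}]
Fix $N$. Since $\mu$ is symmetric, we can represent $T_c^2,T_c^4,\dots,T_c^{2N}$ by words $W_1,\dots,W_N$ of one common length $\ell$, padding with pairs $ss^{-1}$. Divide the random word into $Q=\lfloor n/\ell\rfloor$ segments of length $\ell$ and a remainder. Choose one segment uniformly at random, and let $Y_n^{(m)}$ be the manifold obtained by overwriting it with $W_m$.

Let $p_m$ be the probability of $W_m$, and let $X_m$ be the number of segments of a word which spell $W_m$. The law of the overwritten word has density $X_m/(p_mQ)$ with respect to the original law. As $X_m$ is binomial, the two laws differ by at most $(p_mQ)^{-1/2}$ in total variation. Hence, as $n\to\infty$,
$$\mathrm{Prob}\big(\dim\HF(Y_n)\leq R\big)=\frac1N\sum_{m=1}^N\mathrm{Prob}\big(\dim\HF(Y_n^{(m)})\leq R\big)+o(1).$$
The words $f$ and $f'$ before and after the chosen segment are random words whose lengths tend to infinity in probability. By theorem~\ref{thm:distance}, they satisfy the hypothesis of lemma~\ref{lem:triangle} with probability tending to one. When they do, at most $R+1$ values of $m$ give $\dim\HF(Y_n^{(m)})\leq R$. The left hand side is thus at most $(R+1)/N+o(1)$. Since $N$ is arbitrary, the theorem follows.
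\end{proof}

\end{document}
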